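\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Claim}[Theorem]{Claim}
\theoremstyle{definition}
\newtheorem{Question}[Theorem]{Question}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\KK}{\mathbb K}

\begin{document}

\title{Arakelov and Szpiro Inequalities in Large Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the coefficient $g/2$ in the Arakelov inequality can be lowered to $(25g+55)/72$ for every semistable family of complex curves of genus $g$. This answers, with an explicit gap, Bieri's question on families approaching the Arakelov equality. The same proof lowers the coefficient $4g+2$ in Beauville's Szpiro inequality to $5(g+6)/2$.
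\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A {\em semistable fibration} is a morphism $f:X\to B$ such that
\begin{enumerate}
\item[F1.] $X$ is a smooth complex projective surface and $B$ is a smooth projective curve of genus $b$,
\item[F2.] the general fiber is a connected curve of genus $g\ge 2$, and
\item[F3.] all fibers are reduced and nodal and contain no $(-1)$-curve.
\end{enumerate}
We also require that
\begin{enumerate}
\item[F4.] $f$ is not isotrivial.
\end{enumerate}
Let $s$ be the number of singular fibers and $\delta_f$ their total number of nodes. We write
$$
e=2b-2+s,\qquad \chi_f=\deg f_*\omega_f,\qquad K_f^2=\omega_f^2=12\chi_f-\delta_f .
$$
The Arakelov inequality \cite{Ara,Fal,Del} and Beauville's Szpiro inequality \cite{Bea} are
\begin{equation}\label{classical}
0<\chi_f\le \frac g2\,e\qquad\text{and}\qquad \delta_f\le(4g+2)\,e .
\end{equation}
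Both follow from Vojta's canonical class inequality \cite{Voj} and the slope inequality of Cornalba--Harris and Xiao \cite{CH,Xia}:
\begin{equation}\label{two}
\frac{4(g-1)}{g}\chi_f\le K_f^2\le(2g-2)\,e .
\end{equation}

For families of abelian varieties, the Arakelov bound is attained in every dimension. S.-L. Tan \cite{Tan} proved that it is strict for families of curves. M. Bieri \cite{Bie} calls $L_f=2\chi_f/e$ the {\em speed} of $f$. It is the sum of the nonnegative Lyapunov exponents of the Hodge bundle. He raised the following problem.

\begin{Question}\label{question}
Is there a sequence of fibrations satisfying F1--F4 which approaches the Arakelov equality, that is, along which $L_f/g\to1$?
\end{Question}

Bieri excluded sequences of smooth fibrations and sequences of bounded base genus, and he showed that $L_f<g-1$ for non-hyperelliptic fibrations with $g\ge13$. For smooth fibrations, two recent preprints \cite{Ko1,Ko2} improve the right hand side of \eqref{two} by a factor $1-\varepsilon$. Our result needs no hypothesis on the base or on the fibers.

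\begin{Theorem}\label{main}
Let $f:X\to B$ satisfy F1--F4. Then
\begin{equation}\label{arakelov}
\chi_f\le\frac{25g+55}{72}\,(2b-2+s)
\end{equation}
and
\begin{equation}\label{szpiro}
\delta_f\le\frac52\,(g+6)\,(2b-2+s).
\end{equation}
\end{Theorem}

Thus $L_f/g\le 25/36+O(1/g)$. The proof also gives $L_f/g\le5/6$ in every genus, so the answer to Question \ref{question} is negative.

Hyperelliptic Teichm\"uller curves give examples with $\chi_f=(g+1)e/4$ in every genus \cite{CM}. Hence the best asymptotic coefficient of $g$ in \eqref{arakelov} lies between $1/4$ and $25/72$. We do not determine its exact value.

\section{Outline of the Proof of Theorem \ref{main}}

We improve both sides of \eqref{two}. The left side cannot be improved for double covers of curves of small genus, and for those we bound $\chi_f$ directly.

\subsection{Lower bound for $K_f^2$}

Let $F$ be the geometric generic fiber of $f$.

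\begin{Theorem}\label{slope}
Let $f$ satisfy F1--F4. If $F$ is not a double cover of a curve of genus $h<g/4$, then
$$
K_f^2\ge\frac{24(g-1)}{5g+11}\,\chi_f .
$$
\end{Theorem}

Under essentially the same hypothesis, X. Lu and K. Zuo \cite{LZ} obtained the coefficient $18(g-1)/(4g+3)$. The idea of combining Xiao's inequality with the multiplication map to $f_*\omega_f^{2}$ is taken from their paper. Our gain comes from filtering the target by subspaces over a subfield of the function field of $F$. The limit $24/5$ is optimal, since Stankova's bound $24(g-1)/(5g+1)$ for trigonal fibrations is sharp \cite{Sta}.

\subsection{Upper bound for $K_f^2$}

\begin{Proposition}\label{canonical}
If $f$ satisfies F1--F4, then $K_f^2\le\frac53(g-1)\,e$.
\end{Proposition}

We know of no published source for this inequality and prove it in Section \ref{sectop}. The proof is a topological estimate of Milnor--Wood type \cite{Mil,Woo}. This approach to the characteristic classes of surface bundles goes back to Morita \cite{Mor} and Hamenst\"adt \cite{Ham}. The constant is the one realized by Teichm\"uller curves of quadratic differentials with simple zeros (cf.\ \cite{EKZ}). Together with the left side of \eqref{two}, the proposition gives $L_f\le 5g/6$.

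\subsection{Double covers}

Let $B^\circ\subset B$ be the set of regular values of $f$. We call a base change {\em allowable} if it is \'etale over $B^\circ$. It multiplies $e$, $\chi_f$, $K_f^2$ and $\delta_f$ by its degree. Since $e>0$, there are allowable base changes of arbitrarily large degree.

Suppose that $F$ is a double cover of a curve of genus $h$, with $n=2g+2-4h$ branch points. After an allowable base change, the involution and its fixed points are defined over $B^\circ$, and the quotient extends to a family $\varphi:Y\to B$ of stable $n$-pointed curves, smooth over $B^\circ$. Let $\chi_\varphi=\deg\varphi_*\omega_\varphi$.

\begin{Proposition}\label{double}
In this situation,
$$
\chi_f\le2\chi_\varphi+\frac{g+1-2h}{4}\,e .
$$
\end{Proposition}

\begin{Remark}
For $h=0$, this says that every hyperelliptic fibration has $L_f\le(g+1)/2$. It contradicts the hyperelliptic examples stated in \cite[Theorem 1.4]{Bie}, as does \eqref{arakelov} for large $g$. We have not traced the discrepancy in those constructions. No result of \cite{Bie} is used below.
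\end{Remark}

\subsection{Theorem \ref{slope} and Propositions \ref{canonical} and \ref{double} imply Theorem \ref{main}}

If $F$ is not a double cover of a curve of genus $h<g/4$, then
$$
\chi_f\le\frac{5g+11}{24(g-1)}K_f^2\le\frac{25g+55}{72}\,e
$$
and
$$
\delta_f=12\chi_f-K_f^2\le\frac{3g+13}{2(g-1)}K_f^2\le\frac{15g+65}{6}\,e .
$$
These give \eqref{arakelov} and \eqref{szpiro}.

Otherwise we apply Proposition \ref{double} with $g\ge4h+1$ and use induction on $g$. Note that $\delta_f\le(8+4/g)\chi_f$ by \eqref{two}.

Suppose that $h\le4$. The classical Arakelov inequality gives $\chi_\varphi\le he/2$. Hence
$$
\frac{\chi_f}{e}\le\frac{g+1+2h}{4}\le\frac{25g+55}{72}
\qquad\text{and}\qquad
\frac{\delta_f}{e}\le2g+4h+4\le\frac52g+12 .
$$

Suppose that $h\ge5$. Then $\chi_\varphi\le(25h+55)e/72$, either by induction or because $\varphi$ is isotrivial as a family of unpointed curves and $\chi_\varphi=0$. Since $7g\ge28h+7\ge14h+73$,
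$$
\frac{\chi_f}{e}\le\frac{18g+14h+128}{72}\le\frac{25g+55}{72}.
$$
Finally, $14h\le7g/2$ and $g\ge21$, so
$$
\frac{\delta_f}{e}\le\Big(8+\frac4g\Big)\frac{43g+256}{144}\le\frac52g+15 .
$$
This proves Theorem \ref{main}.

\section{Proof of Theorem \ref{slope}}

\subsection{Harder--Narasimhan filtrations}

The bundles $f_*\omega_f$ and $f_*\omega_f^2$ are nef \cite{Vie}, of degrees $\chi_f$ and $K_f^2+\chi_f$. Their Harder--Narasimhan subbundles with slopes $\ge t$ define subspaces
$$
V^t\subset H^0(K_F)\qquad\text{and}\qquad U^t\subset H^0(2K_F).
$$
Minimal slopes add under tensor products in characteristic zero, so
$$
V^t\cdot V^{t'}\subset U^{t+t'} .
$$
Let $r(t)=\dim V^t$ and $R(t)=\dim U^t$. Let $\mu$ be the maximal slope of $f_*\omega_f$. For $t\le\mu$, let $d(t)$ be the degree of the moving part of $|V^t|$. These are left continuous step functions, and
\begin{equation}\label{degrees}
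\chi_f=\int_0^\mu r,\qquad K_f^2+\chi_f=\int_0^\infty R .
\end{equation}
Xiao's inequality \cite[Lemma 2]{Xia}, applied to the whole filtration and to its first step, gives
\begin{equation}\label{xiao}
K_f^2\ge2\int_0^\mu d\qquad\text{and}\qquad K_f^2\ge(2g-2)\mu .
\end{equation}
It suffices to prove
\begin{equation}\label{goal}
\int_0^\infty R+\frac12\int_0^\mu d\ \ge\ \int_0^\mu(7r-8).
\end{equation}
Indeed, \eqref{degrees}--\eqref{goal} yield $\frac54K_f^2\ge6\chi_f-4K_f^2/(g-1)$, which is the theorem.

We use two classical facts \cite[Chapter III]{ACGH}.
\begin{itemize}
\item If $V$ and $V'$ are nonzero finite dimensional spaces of rational functions on a curve, then
\begin{equation}\label{hopf}
\dim V\cdot V'\ge\dim V+\dim V'-1 .
\end{equation}
\item If $\dim V=r\ge2$ and $V$ maps the curve birationally onto a curve of degree $\delta$, then Castelnuovo's lemma gives
\begin{equation}\label{castel}
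\dim V\cdot V\ge r+\min(\delta,2r-3).
\end{equation}
\end{itemize}

By hypothesis, $F$ is not hyperelliptic. Let $t_1\ge0$ be the largest $t$ such that $V^t$ defines a birational map. For $t\le t_1$, Clifford's theorem gives $d(t)\ge2r(t)-2$, so $R(2t)\ge3r(t)-3$ by \eqref{castel}. Therefore
$$
2R(2t)+\tfrac12d(t)\ge7r(t)-7\qquad\text{for }0\le t\le t_1 .
$$
So we may assume that $t_1<\mu$, and it is enough to find $t_0\in[0,t_1]$ with
\begin{equation}\label{tail}
\int_{2t_0}^\infty R+\frac12\int_{t_0}^\mu d\ \ge\ \int_{t_0}^\mu(7r-8).
\end{equation}

Divide by a nonzero element of $V^\mu$ and by its square, so that $V^t$ and $U^t$ become spaces of rational functions on $F$, with $1\in V^\mu$. Let $\KK$ be the subfield generated by the $V^t$ with $t>t_1$. Let $m\ge2$ be its index in the function field of $F$, where $m=\infty$ if $\KK$ consists of constants. Fix $y\in V^{t_1}\setminus\KK$.

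\subsection{The case $m\ne3$}

We take $t_0=t_1$. For $u>2t_1$, the space $U^u$ contains $V^{u/2}\cdot V^{u/2}\subset\KK$ and $yV^{u-t_1}\subset y\KK$, and their sum is direct. Hence
$$
\int_{2t_1}^\infty R\ge\int_{t_1}^\mu\big(2\dim V^t\cdot V^t+r(t)\big)\,dt .
$$
So \eqref{tail} follows once we show that, for $t_1<t\le\mu$,
\begin{equation}\label{pointwise}
2\dim V^t\cdot V^t+r+\tfrac12d\ge7r-5 .
\end{equation}

If $r=1$, or if $V^t$ defines a map of degree at least $4$, then $d\ge4(r-1)$ and \eqref{pointwise} follows from \eqref{hopf}.

The degree of the map is a multiple of $m$, so the only other possibility is a double cover of a curve of geometric genus $h$ and degree $\delta=d/2\le g-1$. By hypothesis, $g\le4h$. By Clifford's theorem and Riemann--Roch, either $\delta\ge2r-2$ or $\delta\ge r-1+h$. In the second case $r+h\le g\le4h$, so $h\ge r/3$. In both cases
$$
\min(\delta,2r-3)\ge\frac{4r-5}3 ,
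$$
and \eqref{pointwise} follows from \eqref{castel}.

\subsection{The case $m=3$}

The function field of $F$ has the filtration
$$
\KK\ \subset\ \KK+\KK y\ \subset\ \KK+\KK y+\KK y^2 ,
$$
whose graded pieces we identify with $\KK$. Let $V_i^t,U_i^t\subset\KK$ be the graded pieces of $V^t$ and $U^t$ for $i=0,1,2$, and let $r_i(t)$ and $R_i(t)$ be their dimensions. Then
\begin{equation}\label{graded}
V_i^t\cdot V_j^{t'}\subset U_{i+j}^{t+t'}\qquad\text{for }i+j\le2,
\end{equation}
and
\begin{equation}\label{triple}
d(t)\ge3r_0(t)-3 .
\end{equation}
We have $r_1(t)\ge1$ for $t\le t_1$, and $r_1(t)=r_2(t)=0$ for $t>t_1$.

Let $t_0$ be the largest $t\in[0,t_1]$ such that
\begin{equation}\label{t0}
2r_1(t)\ge r_0(t)-1\qquad\text{or}\qquad r_2(t)>0 .
\end{equation}
Such $t$ exist. Indeed, if $r_2(0)=0$, then $r_0(0)+r_1(0)=g$, and the first condition at $t=0$ follows from \eqref{triple}. Put
$$
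\ell=\mu-t_0,\qquad I=\int_{t_0}^\mu r_0,\qquad J=\int_{t_0}^\mu r_1,\qquad k=\max_{t>t_0}r_0(t)\ge2 .
$$
For $t>t_0$, we have $r_2(t)=0$ and $2r_1(t)\le k-2$. In particular, the right hand side of \eqref{tail} is $7I+7J-8\ell$.

By \eqref{hopf}, \eqref{graded} and \eqref{triple},
\begin{equation}\label{easy}
\int_{2t_0}^\infty R_0\ge4I-2\ell,\qquad
\int_{2t_0}^\infty R_2\ge4J-2\ell,\qquad
\frac12\int_{t_0}^\mu d\ge\frac32I-\frac32\ell .
\end{equation}
So it remains to prove
\begin{equation}\label{last}
\int_{2t_0}^\infty(R_1+R_2)\ge\frac32I+7J-\frac92\ell .
\end{equation}

\begin{Claim}\label{BM}
Let $p$ be a real number such that $0<p\le r_1(t_0)$ and $r_1(t)\le p$ for $t>t_0$. Then
$$
\int_{2t_0}^\infty R_1\ge\Big(1+\frac pk\Big)I+\Big(1+\frac kp\Big)J-2\ell .
$$
\end{Claim}

\begin{proof}
For $0<\theta<1$, the sets
$$
\{t\ge t_0:r_0(t)\ge\theta k\}\qquad\text{and}\qquad\{t\ge t_0:r_1(t)\ge\theta p\}
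$$
are intervals containing $t_0$. The integrals of their lengths over $\theta$ are $I/k$ and $J/p$. On the sum of the two intervals, $R_1+1\ge\theta(k+p)$ by \eqref{hopf} and \eqref{graded}. Integrating over $\theta$, we obtain
$$
\int_{2t_0}^{2\mu}(R_1+1)\ge(k+p)\Big(\frac Ik+\frac Jp\Big).
$$
\end{proof}

Suppose that the first condition in \eqref{t0} holds at $t_0$. Then we can take $p=(k-1)/2$. Since $I\le k\ell$, the claim gives
$$
\int_{2t_0}^\infty R_1\ge\frac32I+3J-\frac52\ell ,
$$
and \eqref{last} follows from \eqref{easy}.

Suppose that $r_2(t_0)>0$. Then $R_2(t+t_0)\ge r_0(t)$ by \eqref{graded}. Together with \eqref{easy}, this gives
$$
\int_{2t_0}^\infty R_2\ge\max(I,4J)-2\ell .
$$
Take $p=\max(1,\max_{t>t_0}r_1(t))$, so that $x=p/k\le1/2$. By the claim, it suffices to check that
$$
xI+\frac Jx+\max(I,4J)\ge\frac12I+6J .
$$
If $4J\ge I$, then $xI+J/x$ is decreasing on $(0,1/2]$, so it is at least $I/2+2J$. If $4J\le I$, then $xI+J/x\ge2\sqrt{IJ}\ge4J$ and $I\ge I/2+2J$. This proves \eqref{last} and Theorem \ref{slope}.

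\section{Proof of Proposition \ref{double}}

From now on, angles are measured in full turns. We write $\angle(u,u')\in(0,1)$ for the counterclockwise angle from a direction $u$ to a different direction $u'$.

\subsection{A decomposition of the base}\label{base}

The curve $y^{2b+1}=x(x-1)$ has genus $b$. Pulling back the two hemispheres of the $x$-line, we divide it into $4b+2$ triangles, all with the same three vertices. The dual decomposition consists of three discs glued along a trivalent graph. Transport it to $B$ so that the critical values of $f$ lie in the interiors of edges, and add a small disc around each critical value as a new face.

We obtain a trivalent graph on $B$ with
$$
4b+2+2s=2e+6
$$
vertices. It has three {\em ordinary} faces and $s$ pairwise disjoint {\em critical} faces. All faces are discs, and the two sides of an edge belong to different faces.

\subsection{Heights of the branch points}

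Let $T_1,\dots,T_n$ be the marked sections of $\varphi:Y\to B$, and let $\psi_i=\omega_\varphi T_i=-T_i^2$. The following is a form of the Milnor--Wood inequality.

\begin{Lemma}\label{MW}
We have $\psi_i\le e$.
\end{Lemma}

\begin{proof}
For $t\in B^\circ$, give the punctured fiber its complete hyperbolic metric. The circle of directions at $T_i(t)$ is the set of geodesics issuing from that cusp, which is $(\partial\HH^2\setminus\{\infty\})/\mathbb Z$. Hence these circles form a flat circle bundle over $B^\circ$.

Over a critical face, consider the component of the central fiber that meets $T_i$, with neighborhoods of the nodes removed. It spreads out to a trivial bundle of subsurfaces. By stability, this subsurface contains an essential arc from the puncture $T_i$ to itself. The geodesic representatives of the arc give a flat section over the boundary of the face. This section is homotopic to the initial direction of the arc, so it extends continuously over the face.

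Choose flat sections over the three ordinary faces so that the sections $u,u'$ on the two sides of each edge are distinct. Rotation through $\angle(u,u')-\frac12$ joins the line spanned by $u$ to the line spanned by $u'$. This trivializes the square of the normal bundle of $T_i$ away from the vertices. Around a vertex the three angles add up to $1$ or $2$, so the total rotation is $\pm\frac12$. Hence $\psi_i\le e+3$. The constant $3$ disappears on taking allowable base changes of large degree.
\end{proof}

\subsection{End of the proof}

Let $\Psi=\sum\psi_i$. By Lemma \ref{MW}, it suffices to show that
\begin{equation}\label{prym}
\chi_f\le2\chi_\varphi+\Psi/8 .
\end{equation}
This inequality can be checked after an arbitrary base change. So we may assume that $f$ has a semistable model, with possibly singular total space, which is an admissible double cover of $Y$ \cite{HM}. Its dualizing sheaf is numerically the pullback of $\omega_\varphi+\frac12\sum T_i$, so
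$$
K_f^2=2\omega_\varphi^2+\tfrac32\Psi .
$$
Over a node of $Y$ of thickness $j$ there are two nodes of thickness $j$ or one of thickness $j/2$. Thus $\delta_f\le2\delta_\varphi$, where $\delta_\varphi$ counts nodes with thickness. Adding, and using $\omega_\varphi^2+\delta_\varphi=12\chi_\varphi$, we obtain \eqref{prym}.

\section{Proof of Proposition \ref{canonical}}\label{sectop}

We construct a topological $2$-cycle dual to $2K_f$ and localize the degree of $K_f$ on it at the vertices of the graph of Section \ref{base}.

\subsection{Ideal triangles and framings}\label{framings}

Let $\Delta$ and $\Delta'$ be open ideal triangles in $\HH^2$ with no common vertex. If they meet, there are two possibilities.
\begin{itemize}
\item Their vertices alternate. We then call them {\em interlaced}. The intersection is a hexagon, and its complement in either triangle consists of three {\em spikes}, each with an ideal {\em tip}.
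\item Their vertices $\xi,\xi',\xi''$ and $\eta,\eta',\eta''$ lie in the cyclic order
\begin{equation}\label{order}
\xi,\ \eta,\ \xi',\ \xi'',\ \eta',\ \eta''
\end{equation}
or its reverse. The intersection is a quadrilateral.
\end{itemize}

A {\em framing} of a complex line bundle $T$ is a nowhere zero section of $T^{\otimes18}$, viewed as a direction defined modulo $1/18$. Rotation numbers and relative Euler numbers are normalized for $T$ itself, so they may be fractional.

For an ideal point $\xi$, let $u_\xi$ be the unit vector field on $\HH^2$ pointing to $\xi$. A triangle $\Delta$ with vertices $\xi,\xi',\xi''$ defines a framing $\tau_\Delta=(u_\xi u_{\xi'}u_{\xi''})^6$ of the tangent bundle of $\HH^2$. Rotation through the angle
$$
\vartheta(\Delta,\Delta')=\frac19\sum_{\xi,\eta}\Big(\angle(u_\xi,u_\eta)-\frac12\Big)=-\vartheta(\Delta',\Delta),
$$
where the sum runs over the vertices of $\Delta$ and $\Delta'$, carries $\tau_\Delta$ to $\tau_{\Delta'}$. We call this homotopy the {\em transition}. Framings and transitions are defined on all of $\HH^2$.

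Suppose that $\Delta$ and $\Delta'$ are interlaced and that $\eta$ is a vertex of $\Delta'$ adjacent to the vertex $\xi$ of $\Delta$. A {\em step} consists of turning a vector from $u_\xi$ to $u_\eta$, through the arc between them, while the framing undergoes the transition. It has sign $+1$ if it is counterclockwise and $-1$ otherwise.

\begin{Lemma}\label{steps}
Consider a closed path carrying a vector $u$ and a framing. Suppose that it consists of steps, and of arcs on which these are $u_\xi$ and $\tau_\Delta$ for a vertex $\xi$ of a triangle $\Delta$. Then the rotation of $u$ relative to the framing is $1/6$ times the signed number of steps.
\end{Lemma}

\begin{proof}
Lift the directions of the vertices of $\Delta$ to three consecutive real angles, with that of $\xi$ in the middle. Let $M(\xi)$ be their mean, and let $\rho(\xi)$ be the middle angle minus $M(\xi)$. Along an arc, the relative rotation is the change of $\rho(\xi)$. For a positive step, the definition gives $\vartheta=M(\eta)-M(\xi)-\frac16$, so the relative rotation is $\rho(\eta)-\rho(\xi)+\frac16$. The terms $\rho$ cancel along a closed path.
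\end{proof}

\subsection{Pairs of laminations}

Let $\Sigma$ be a closed hyperbolic surface of genus $g$. By a {\em lamination} we mean a geodesic pants decomposition together with finitely many spiralling geodesics which cut $\Sigma$ into $4g-4$ ideal triangles. Two laminations are {\em transverse} if they have no closed leaf in common. Their lifts to $\HH^2$ then have no endpoint in common. We pass freely between $\Sigma$ and $\HH^2$.

A {\em field} is a continuous section $q$ of $K_\Sigma^{2}$. Where $q\ne0$, the quadratic form $\operatorname{Re}q(v,v)$ has two orthogonal null lines. They form the {\em cross} of $q$ and bound four quadrants of alternating signs. The {\em index} of $q$ around a closed curve in $\HH^2$ is the rotation of its cross.

We call $q$ {\em positive on} a lamination $\nu$ if $\operatorname{Re}q(v,v)>0$ for all unit vectors $v$ tangent to $\nu$. It is {\em adapted} to a transverse pair $(\nu,\nu')$ if $q$ is positive on $\nu$ and $-q$ is positive on $\nu'$. These conditions are open and convex and can be met locally. So such fields exist, also in families, by a partition of unity.

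\begin{Lemma}\label{pair}
Let $\nu$ and $\nu'$ be transverse.
\begin{enumerate}
\item Each triangle of $\nu$ is interlaced with exactly one triangle of $\nu'$.
\item There is an adapted field with one nondegenerate zero, of index $-\frac12$, at any prescribed point of each of the $4g-4$ hexagons, and with no other zeros.
\item For such a field, each closed spike with tip $\xi$ carries a continuous choice of quadrant $P_\xi$. It contains $u_\xi$ along both infinite sides and near the tip.
\end{enumerate}
\end{Lemma}

\begin{proof}
Take any adapted field and follow the tangent vector around the boundary of a component of $\Sigma\setminus(\nu\cup\nu')$. Along a side, it crosses no null line. At a corner, it turns by less than $\frac12$ and passes to a quadrant of the opposite sign, so it crosses exactly one. Hence the index is $1-\frac44=0$ around a quadrilateral and $1-\frac64=-\frac12$ around a hexagon.

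By compactness, $u_\xi$ is not null in a triangle of $\nu$ sufficiently near its vertex $\xi$. Truncate the triangle there. The tangent vector of the boundary crosses two null lines at each tip, so the index is again $-\frac12$. This proves (1).

Only finitely many components contain zeros, and changing the field in their interiors gives (2). Then a spike is simply connected and free of zeros, which gives (3).
\end{proof}

\subsection{Localization at the vertices}

The vertical tangent bundle $T$, as an oriented plane bundle, does not depend on the conformal structures of the fibers. So we may use any fiberwise hyperbolic metric away from the critical values. We take it to be a product over a small disc $D_p$ around each vertex $p$. Over a small circle around a critical value, we take a Fenchel--Nielsen twist family: a fixed hyperbolic surface is cut along the vanishing cycles and reglued with rotations.

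For each face $\Phi$, choose a lamination $\nu_\Phi$ of the fiber and realize it geodesically in the fibers over $\Phi$. If $\Phi$ is critical, we do this on and outside the small circle, and we include the vanishing cycles among the closed leaves, so that $\nu_\Phi$ is invariant under the monodromy. We choose the three ordinary laminations so that the laminations on the two sides of each edge are transverse. This only requires their pants decompositions to avoid finitely many curves.

Next we choose fiberwise fields $q_\Phi$, positive on $\nu_\Phi$, over the faces with the discs $D_p$ removed. By convexity we can arrange the following.
\begin{itemize}
\item Over an edge between $\Phi$ and $\Phi'$, we have $q_\Phi=-q_{\Phi'}$. At the two ends of the edge, this adapted field is as in Lemma \ref{pair}(2).
\item Over the small circle in a critical face, $q_\Phi$ comes from one field on the fixed surface. On thin collars of the vanishing cycles, this field is the square of the unit covector along the equidistant curves.
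\end{itemize}
The second condition is compatible with positivity, because the leaves in a thin collar are almost parallel to its core. It also lets us extend $q_\Phi$ across the singular fiber as a section of $\omega_f^2$. Outside the collars the family is a product, and we extend it as a constant. On a collar it is homotopic to $(dx/x)^2$, where $xy=t^j$ is the corresponding node of the stable model, and this generates $\omega_f^2$ there. So inside the small circle its zero set is a finite set times a disc.

After a small perturbation, the zeros of the $q_\Phi$ form an oriented surface $Z^\circ$ with boundary over the circles $\partial D_p$. The squares $q_\Phi^2$ glue to a section of $\omega_f^4$. Extend it over the discs $D_p$. Half of its zero cycle is a rational $2$-cycle
$$
Z=Z^\circ+\sum_pZ_p
$$
dual to $2K_f$, where $Z_p$ lies over $D_p$.

A zero of $q_\Phi$ lies in a triangle $\Delta$ of $\nu_\Phi$, where $T=\omega_f^{-1}$ has the framing $\tau_\Delta$. Inside the small circles we extend these framings as constants, and over the edges we join them by transitions. This frames $T$ on $Z^\circ$. Consequently
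\begin{equation}\label{local}
-2K_f^2=\sum_p\epsilon_p ,
\end{equation}
where $\epsilon_p$ is the Euler number of $T$ on $Z_p$ relative to the framing on its boundary.

\begin{Lemma}\label{vertex}
For every vertex $p$, we have $|\epsilon_p|\le\frac53(g-1)$.
\end{Lemma}

By \eqref{local} and Lemma \ref{vertex}, $K_f^2\le\frac53(g-1)(e+3)$. Allowable base changes of large degree remove the constant $3$. So Proposition \ref{canonical} follows from the lemma.

\subsection{Proof of Lemma \ref{vertex}}

Over $D_p$ we have one surface $\Sigma$ with pairwise transverse laminations $\nu_1,\nu_2,\nu_3$. The circle $\partial D_p$ consists of three arcs. Up to sign, the field moves from $q_{31}$ to $q_{12}$ on the first, from $q_{12}$ to $q_{23}$ on the second and from $q_{23}$ to $q_{31}$ on the third. Here $q_{ij}$ is adapted to $(\nu_i,\nu_j)$, and the field on the $i$-th arc is positive on $\nu_i$.

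Project $Z_p$ to a $2$-chain $A$ on $\Sigma$. Its boundary is a framed cycle $\gamma=\gamma_1+\gamma_2+\gamma_3$. In each triangle of $\nu_i$, the chain $\gamma_i$ joins the zero of the initial field to the zero of the final one. The multiplicity of $A$ at a point $x\notin\gamma$ is, up to a fixed sign, half the winding number of $q^2(x)$ along $\partial D_p$. That is, up to a fixed sign it is twice the rotation of the cross at $x$.

We first remove $\gamma_3$. Let $\Delta_3$ be a triangle of $\nu_3$, and let $\Delta_1$ and $\Delta_2$ be the triangles of $\nu_1$ and $\nu_2$ interlaced with it. Both have a vertex between any two vertices of $\Delta_3$, so they meet. Choose $m\in\Delta_1\cap\Delta_2$. Let $\Lambda(\Delta_3)$ be the cycle formed by
\begin{itemize}
\item the segment in $\Delta_2$ from $m$ to the zero of $q_{23}$,
\item the part of $\gamma_3$ in $\Delta_3$, and
\item the segment in $\Delta_1$ from the zero of $q_{31}$ to $m$.
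\end{itemize}
It bounds a compact chain in $\HH^2$. Subtract the projections of these $4g-4$ chains from $A$. We obtain a chain $A'$ whose boundary $\gamma'$ consists of chains in triangles of $\nu_1$ and $\nu_2$. We frame $\gamma'$ by these triangles as before, except that at $m$ we use the two transitions $\Delta_2\to\Delta_3\to\Delta_1$. Since the framings and transitions are defined on all of $\HH^2$, the relative Euler number of $A'$ is still $\epsilon_p$.

\begin{Claim}\label{half}
The multiplicity of $A'$ at every point $x\in\nu_1\cap\nu_2$ is $\pm\frac12$.
\end{Claim}

\begin{proof}
We work in $\HH^2$. Let $l_1$ and $l_2$ be the leaves through $x$. Let $\Delta_3$ be any triangle of $\nu_3$, with $\Delta_1$ and $\Delta_2$ as above. For $i=1,2$, let $H_i$ be the open half-plane bounded by $l_i$ that contains $\Delta_i$. By interlacing, at least two vertices of $\Delta_3$ lie on the ideal boundary of $H_i$. So some vertex $\zeta$ lies on the ideal boundaries of both $H_1$ and $H_2$.

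Consider the ray from $x$ pointing away from $\zeta$. It misses $\Delta_1$ and $\Delta_2$. If $x\notin\Delta_3$, it also misses $\Delta_3$ by convexity, so $\Lambda(\Delta_3)$ has winding number zero about $x$.

Suppose that $x\in\Delta_3$. The ray leaves $\Delta_3$ at a point $x'$ of the side $l_3$ opposite to $\zeta$. The winding number of $\Lambda(\Delta_3)$ about $x$ is given by the intersection of $\gamma_3$ with $[x,x']$. This intersection counts the zeros of the field on $[x,x']$ over the third arc. So subtracting this winding number amounts to evaluating the field at $x'$ instead of $x$ over the third arc. Precisely, the multiplicity of $A'$ at $x$ is, up to sign, twice the rotation of the cross along the following loop:
\begin{itemize}
\item the first two arcs of $\partial D_p$, at the point $x$;
\item the field $q_{23}$, from $x$ to $x'$;
\item the third arc of $\partial D_p$, at the point $x'$;
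\item the field $q_{31}$, from $x'$ to $x$.
\end{itemize}

Each of $l_1$ and $l_2$ cuts off one vertex of $\Delta_3$ other than $\zeta$, and therefore crosses $l_3$. The only zero of $q_{23}$ in $\overline\Delta_3$ lies in $H_2$. So within the convex set $\overline\Delta_3\setminus H_2$ we can replace $[x,x']$ by the path along $l_2$ and $l_3$. In the same way, we replace the return path by the path along $l_3$ and $l_1$.

The loop now has three parts. On the $i$-th part the point lies on $l_i$, and the direction of $l_i$ is never null. Where two parts meet, the quadratic form has opposite signs on the two leaves. If $x$ lies on a leaf $l_3$ of $\nu_3$, the constant loop at $x$ already has these properties.

In the Klein model the leaves have constant directions. Lift them to real angles with $\theta_1<\theta_2<\theta_3<\theta_1+\frac12$; the reverse order is symmetric. Passing from $\theta_1$ to $\theta_2$, to $\theta_3$ and to $\theta_1+\frac12$ crosses three null lines in all. For a stationary cross, a half turn crosses two. So the cross has rotated by $\pm\frac14$.
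\end{proof}

We may deform $\gamma'$ within the triangles, keeping each junction in the intersection of its two triangles. This changes neither $\epsilon_p$ nor the multiplicities in Claim \ref{half}. Choose a center in each hexagon of $(\nu_1,\nu_2)$. We may then assume that $\gamma'$ consists of one path for each $\Delta_3$, made of two geodesic segments, which runs from the center in $\Delta_2$ to $m$ and on to the center in $\Delta_1$. If $\Delta_1$ and $\Delta_2$ are interlaced, we take $m$ to be the center, and the path becomes a constant component of $\gamma'$.

Now choose one corner of each hexagon. Let $q^*$ be a field as in Lemma \ref{pair}(2) for $(\nu_1,\nu_2)$, with its zeros very close to the chosen corners. Computing the Euler number with the cross of $q^*$, we obtain
\begin{equation}\label{euler}
\epsilon_p=-\frac12\sum_{q^*(z)=0}\operatorname{mult}_zA'\ -\ W ,
\end{equation}
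where $W$ is the rotation of the cross relative to the framing along $\gamma'$. By Claim \ref{half}, the first term has absolute value at most $(4g-4)/4=g-1$. It remains to compute $W$.

On a constant component, $\Delta_1$, $\Delta_2$ and $\Delta_3$ are pairwise interlaced. Three steps of the same sign then lead from one vertex of $\Delta_1$ to the next. By the formula for $\vartheta$ in the proof of Lemma \ref{steps}, the framing rotates by $\pm(\frac13-\frac36)$. So this component contributes $\pm\frac16$ to $W$.

On the other components we use an auxiliary vector $u$. Here $\Delta_1\cap\Delta_2$ is a quadrilateral. In the notation of \eqref{order}, it lies in the spike of $\Delta_1$ with tip $\xi$ and in the spike of $\Delta_2$ with tip $\eta$. Let $u=u_\eta$ on the segment in $\Delta_2$ and $u=u_\xi$ on the segment in $\Delta_1$. Inside the spikes we measure the angle of $u$ from the quadrants $P_\eta$ and $P_\xi$ of Lemma \ref{pair}(3). The rotation of $u$ relative to the cross is then $\frac14$ times the signed number of changes of quadrant. Its rotation relative to the framing is given by Lemma \ref{steps}, and $W$ is the second minus the first. There are two kinds of junctions.

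\begin{itemize}
\item {\em At $m$.} The triangle $\Delta_3$ has one vertex between $\xi'$ and $\xi''$, one between $\eta'$ and $\eta''$, and a third vertex $\zeta$ between $\xi$ and $\eta$. We turn $u$ from $u_\eta$ through $u_\zeta$ to $u_\xi$. These are two steps of the same sign. At a corner of the quadrilateral, this turn is less than $\frac12$ and crosses exactly one null line. So it is one change of quadrant, of the same sign. The contribution to $W$ is $\pm(\frac26-\frac14)=\pm\frac1{12}$.

\item {\em At the center of a hexagon.} The path arrives from one spike and leaves by another. Suppose that the second is $j$ places counterclockwise from the first, among the six spikes around the hexagon. Avoiding the zero of $q^*$, we can push the path onto the part of the boundary that misses the chosen corner. It then passes a signed number $\sigma\in\{j,j-6\}$ of corners. We turn $u$ by $\sigma$ steps, one at each corner. Each of them crosses exactly one null line. The contribution to $W$ is $\sigma(\frac16-\frac14)$.
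\end{itemize}

Finally, we average \eqref{euler} over all choices of corners. In each hexagon, $\sigma=j$ for $6-j$ choices and $\sigma=j-6$ for the other $j$ choices. So the mean of $\sigma$ is zero. What remains of $W$ is one term $\pm\frac16$ or $\pm\frac1{12}$ for each of the $4g-4$ triangles of $\nu_3$. Therefore
$$
|\epsilon_p|\le(g-1)+\frac{4g-4}{6}=\frac53(g-1).
$$
This proves Lemma \ref{vertex} and completes the proof of Theorem \ref{main}.

\end{document}
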